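# A short proof of the generalized Heawood bound, and Kühnel's inequality for almost embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goaoc, Mabillard, Paták, Patáková, Tancer and Wagner bounded, in terms of one Betti number, the $n$ for which the $k$-skeleton of the $n$-simplex almost embeds in a manifold. We replace their argument by a half-page one. It covers $q$-fold intersections for all prime powers $q$ and improves their bound. For $q=2$ we also give an independent elementary proof, which yields the inequality conjectured by Kühnel.

## 1. Results

Let $k\ge1$, and let $\Delta_n^{(k)}$ be the $k$-skeleton of the $n$-simplex. A continuous map defined on a simplicial complex is a *$q$-almost embedding* if the images of any $q$ pairwise disjoint faces have no common point. For $q=2$ it is an *almost embedding*.

Manifolds are topological, and need not be compact, orientable or triangulable. In the proofs we assume that they are connected and without boundary. This loses nothing: pass to a component and attach an open collar.

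Fix a power $q\ge2$ of a prime $p$. For a manifold $M$ put
$$b=\dim H_k(M;\mathbb F_p),\qquad s=qk+2q-2,\qquad t=s-2k.$$
We assume $b<\infty$, since otherwise the bounds below are vacuous.

### Known results

Goaoc et al. [G, Theorems 2 and 3] proved that if $\Delta_n^{(k)}$ $q$-almost embeds in a $d$-manifold $M$ with $(q-1)d\le qk$, then
$$n\le t\binom sk b+s+t. \tag{1}$$
Their main theorem is the case $q=2$, $d=2k$, which reads $n\le 2\binom{2k+2}{k}b+2k+4$. It was motivated by Kühnel's conjecture [K] that
$$\binom{n-k-1}{k+1}\le\binom{2k+1}{k+1}b \tag{2}$$
whenever $\Delta_n^{(k)}$ embeds in a compact $(k-1)$-connected $2k$-manifold.

For $q=2$ and compact PL $2k$-manifolds, Paták and Tancer [PT] proved $n\le(k+1)b+2k+1$. Kogan and Skopenkov [KS] shortened their proof, and this is the simplest earlier proof I know. It combines intersection forms, a higher-dimensional linking theorem and an induction on ranks of matrices. In the same setting, Dzhenzher and Skopenkov [DS] proved $b\ge (n-4k-2)^2/(2^k(k+1)^2)$ for $n\ge5k+3$.

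Adiprasito [A] derives (2) for sufficiently tame embeddings from his Lefschetz theory; see [PT, DS] for discussion of its scope and status. For topological manifolds, or for $q>2$, I know of no proof of (1) other than the original.

### What is new

**Theorem A.** *If $\Delta_n^{(k)}$ $q$-almost embeds in a $d$-manifold $M$ with $(q-1)d\le qk$, then*
$$n\le t(k+1)b+s+t-1 .$$

Since $k+1\le\binom sk$, this contains (1) in all cases. Like [G], we reduce to the following form of the van Kampen–Flores theorem, which does not involve $b$.

**Theorem V** (Volovikov [V]). *Let $M$ be a $d$-manifold with $(q-1)d\le qk$. A map $\Delta_s^{(k)}\to M$ that is zero on $H_k(\,\cdot\,;\mathbb F_p)$ is not a $q$-almost embedding.*

This reduction is the whole content of [G]. We keep their Kneser colouring. One greedy choice and the Hurewicz theorem replace their multipoints, affine Tverberg lemma, dimension count, signed chain maps and special subdivisions.

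Section 2 is the complete reduction. Theorem V is quoted in [G] only for compact $M$, so Section 3 recalls its proof in a form that needs no compactness.

Section 4 is independent of both. It gives a second proof of the main theorem of [G], using only intersection numbers and linear algebra, and it reaches the conjectured bound.

**Theorem B.** *Let $p=2$ and $n\ge 2k+2$. If $\Delta_n^{(k)}$ almost embeds in a $2k$-manifold $M$, then (2) holds.*

This is Kühnel's conjecture in the stronger form proposed in [G], for almost embeddings and with no connectivity assumption. For $k=1$ it is Heawood's inequality.

## 2. Proof of Theorem A

The idea is to set aside small groups of vertices, each carrying all the homology that the remaining vertices carry, and to use them to cancel that homology.

Let $K=\Delta_n^{(k)}$, let $f\colon K\to M$ be a $q$-almost embedding, and suppose that
$$n\ge t\bigl((k+1)b+1\bigr)+s.$$
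For a nonempty set $T$ of vertices, let $K_T$ be the induced subcomplex. It is the $k$-skeleton of a simplex, so it is $(k-1)$-connected. For any fixed $v\in T$, its $k$-cycles are generated by the boundaries $\partial(v\sigma)$, where $\sigma$ runs over the $k$-faces in $T\setminus\{v\}$. Let $V(T)$ be the image of
$$f_*\colon H_k(K_T;\mathbb Z)\to H_k(M;\mathbb F_p).$$
This is a vector space of dimension at most $b$.

**Step 1: set vertices aside.** At most $b$ of the classes $f_*\partial(v\sigma)$ suffice to span $V(T)$. So every $T$ has a subset $U$ with $|U|\le(k+1)b+1$ and $V(U)=V(T)$.

Choose such a subset $U_1$ of the set of all vertices, then such a subset $U_2$ of the remaining vertices, and so on up to $U_t$. At least $s+1$ vertices are left. Call $s+1$ of them $S=\{0,1,\dots,s\}$. Each $U_j$ was chosen from a set containing $S$, so
$$V(S)\subseteq V(U_j)\qquad(j=1,\dots,t). \tag{3}$$

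**Step 2: colour.** Give each $k$-face $\sigma\subseteq\{1,\dots,s\}$ the colour $c(\sigma)=\min(\min\sigma,\,t)$. Faces of colour $j<t$ contain $j$. Faces of colour $t$ are $(k+1)$-subsets of the $(2k+1)$-set $\{t,\dots,s\}$. Hence disjoint faces have different colours.

For these faces put $L_\sigma=K_{\sigma\cup U_{c(\sigma)}}$. For all other faces of $K_S$ put $L_\sigma=\sigma$. Then disjoint faces $\sigma,\tau$ of $K_S$ have disjoint subcomplexes $L_\sigma,L_\tau$.

**Step 3: cancel.** For each coloured face $\sigma$, (3) gives an integral $k$-cycle $y_\sigma$ in $K_{U_{c(\sigma)}}\subseteq L_\sigma$ with
$$f_*y_\sigma=-f_*\partial(0\sigma).$$
By the Hurewicz theorem, $\pi_k(L_\sigma)\to H_k(L_\sigma;\mathbb Z)$ is onto, also when $k=1$. So $y_\sigma$ is represented by a sphere in $L_\sigma$ based at the centre of $\sigma$.

Let $g\colon K_S\to K$ be the inclusion, modified inside each coloured face $\sigma$ by pinching off a sphere at the centre and mapping it in this way. The only coloured face in $\partial(0\sigma)$ is $\sigma$, and its coefficient is $1$. Therefore
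$$(fg)_*\partial(0\sigma)=f_*\partial(0\sigma)+f_*y_\sigma=0 .$$
So $fg$ is zero on $H_k(K_S;\mathbb F_p)$.

On the other hand, $g(\sigma)\subseteq L_\sigma$ for every face $\sigma$. Thus $g$ sends points in pairwise disjoint faces to points in pairwise disjoint faces, and $fg$ is a $q$-almost embedding. This contradicts Theorem V. ∎

## 3. Volovikov's theorem

Nothing in this section is new. It combines Volovikov's diagonal-class argument with the constraint trick of Gromov and of Blagojević, Frick and Ziegler [BFZ].

Let $G$ be the elementary abelian group of order $q$. It acts on $q$-fold products by permuting the factors regularly. Write $H_G^*$ for Borel cohomology with coefficients in $\mathbb F_p$. We use three standard facts.

**(a)** The union $X\subset(\Delta_s)^q$ of all products of $q$ pairwise disjoint faces is $(s-q)$-connected [BSS]. Hence $H^i(BG)\to H_G^i(X)$ is injective for $i\le s-q+1=qk+q-1$.

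**(b)** The Euler class $e\in H^{q-1}(BG)$ of $W=\mathbb R^q/\mathbb R(1,\dots,1)$ is not nilpotent. Indeed, $W$ is a sum of nontrivial real or complex characters, so $e$ is a product of nonzero elements of the polynomial subring of $H^*(BG)$.

**(c)** If two maps $Z\to Z'$ agree on $\mathbb F_p$-homology, then their $q$-th Cartesian powers agree on $H_G^*$. Indeed, over a field the two maps are chain homotopic, and by Steenrod's construction $H_G^*(Z^q)$ is a chain-homotopy-invariant functor of $C_*(Z;\mathbb F_p)$ [M, §§1, 7].

*Proof of Theorem V.* Let $D\subset M^q$ be the diagonal, and put $\ell=(q-1)d$. The pair $(M^q,M^q\setminus D)$ fibres over $M$ with fibre $(M^{q-1},M^{q-1}\setminus\mathrm{pt})$. This bundle is $\mathbb F_p$-orientable, because $p=2$ or $q-1$ is even. By the Thom isomorphism, the cohomology of the pair is $0$ below degree $\ell$ and $\mathbb F_p$ in degree $\ell$.

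The $p$-group $G$ acts trivially on $\mathbb F_p$, so the Thom class lifts uniquely to $H_G^\ell(M^q,M^q\setminus D)$. Over a chart it is the Thom class of $W^{\oplus d}$. Its image $\theta\in H_G^\ell(M^q)$ therefore vanishes on $M^q\setminus D$ and restricts to $e^d$ at a point of $D$.

Let $K=\Delta_s^{(k)}$, and suppose that $f\colon K\to M$ is a $q$-almost embedding that is zero on $H_k$. Then $f$ agrees on homology with a constant map, so $(f^q)^*\theta=e^d$ by (c). The map $f^q$ sends $Y=X\cap K^q$ into $M^q\setminus D$. Hence $e^d$ vanishes on $Y$, and on an invariant open neighbourhood that deformation retracts to $Y$.

Every point of $X$ has a coordinate in $K$, since $q(k+2)>s+1$. So the equivariant map
$$X\to W,\qquad x\mapsto(\operatorname{dist}(x_i,K))_{i=1}^q,$$
has no zero outside $Y$. Thus $e$ vanishes on $X\setminus Y$, and the product $e^{d+1}$ vanishes on $X$. Its degree is at most $qk+q-1$, which contradicts (a) and (b). ∎

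## 4. Proof of Theorem B

Let $K=\Delta_n^{(k)}$, and let $f\colon K\to M$ be an almost embedding in a $2k$-manifold. Coefficients lie in a field $F$ of characteristic $2$, so $\dim_F H_k(M;F)=b$.

### 4.1. Van Kampen's number

Two singular $k$-chains $z,w$ in $M$, each missing the boundary of the other, have an intersection number $z\cdot w$. It is the value on $z\times w$ of the mod 2 Thom class of the diagonal [D, Ch. VIII]. It is bilinear and symmetric, vanishes for disjoint chains, is unchanged by small homotopies, and counts transversal crossings in a chart. For cycles it depends only on the homology classes.

Order the vertices of $K$. Define a symmetric bilinear form $\nu$ on $C_k(K;F)$ by setting $\nu(\sigma,\tau)=1$ if $\sigma,\tau$ are disjoint and their vertices alternate, and $\nu(\sigma,\tau)=0$ otherwise. Let $\gamma\colon K\to\mathbb R^{2k}$ be the linear map that places the vertices in order on the moment curve. The unique Radon partition of $2k+2$ points on this curve is the alternating one. So
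$$\gamma\sigma\cdot\gamma\tau=\nu(\sigma,\tau)\qquad\text{for disjoint }\sigma,\tau. \tag{4}$$

Regard $k$-chains as linear polynomials in commuting variables $\sigma$, one for each $k$-face. A symmetric bilinear form is then a linear functional on homogeneous quadratic polynomials. Call such a polynomial *separated* if it involves only monomials $\sigma\tau$ with $\sigma\cap\tau=\emptyset$.

For compact PL manifolds, the next lemma is a form of the obstruction in [PT].

**Lemma 1.** *If $z_i,w_i$ are $k$-cycles in $K$ and $\sum_i z_iw_i$ is separated, then*
$$\sum_i\nu(z_i,w_i)=\sum_i f_*z_i\cdot f_*w_i .$$

*Proof.* Regard $\gamma$ as a map into a chart of $M$. The skeleton $K^{(k-1)}$ is contractible in $K$, so $f$ and $\gamma$ are homotopic on it. This gives a map $\Phi$ to $M$ from the $k$-dimensional cell complex
$$P=\bigl(K\times\{0,1\}\bigr)\cup \bigl(K^{(k-1)}\times[0,1]\bigr),$$
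equal to $f$ at level $0$ and to $\gamma$ at level $1$.

After a small homotopy, disjoint closed cells whose dimensions sum to less than $2k$ have disjoint images. This needs no PL structure on $M$. Triangulate $P$ so finely that any two simplices have disjoint images or images in a common chart. Then separate the offending pairs one at a time by general position in that chart, keeping each change small enough to preserve what has been achieved.

Define a symmetric bilinear form $\beta$ on $C_k(P;F)$ by setting $\beta(\xi,\eta)=\Phi\xi\cdot\Phi\eta$ for disjoint cells $\xi,\eta$, and $\beta(\xi,\eta)=0$ for all other pairs of cells. Put $h\sigma=\partial(\sigma\times[0,1])$, which is a cycle in $P$, and extend $h$ linearly.

For disjoint $\sigma,\tau$ we have $\beta(h\sigma,h\tau)=\Phi h\sigma\cdot\Phi h\tau$. Since $\sum z_iw_i$ is separated, it follows that
$$\sum_i\beta(hz_i,hw_i)=\sum_i\Phi hz_i\cdot\Phi hw_i .$$
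For a cycle $z$ we have $hz=z\times0+z\times1$.

On the left, pairs of cells at level $0$ contribute $0$, because $f$ is an almost embedding. Pairs at level $1$ contribute $\sum\nu(z_i,w_i)$, by (4). The mixed terms vanish, because cycles in the chart are null-homologous. For the same reason the right side equals $\sum f_*z_i\cdot f_*w_i$. ∎

### 4.2. A large space of cycles

The use of generic coordinates in characteristic $2$ to make a quadratic form anisotropic is due to Papadakis and Petrotou [PP]. The cycles below are modelled on stresses, and the final count parallels that of Novik and Swartz [NS] for triangulated manifolds. No result of these papers is used.

Put $m=k+1\ge2$ and $r=n+1-2m\ge1$. Name the vertices $1,\dots,2m,1',\dots,r'$. Let $F=\mathbb F_2(a_{ij})$, with indeterminates $a_{ij}$ for $i\in[2m]$ and $j\in[r]$. Let $R$ be the space of homogeneous polynomials of degree $m$ in $F[x_1,\dots,x_r]$. Then
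$$\dim R=\binom{r+m-1}{m}=\binom{n-k-1}{k+1}.$$

Let $A=(\mathrm{Id}\mid(a_{ij}))$. This matrix has $2m$ rows and one column for each vertex. Put $u_i=\sum_ja_{ij}x_j$ and $u_{j'}=x_j$, and write $u_T=\prod_{v\in T}u_v$ for a set $T$ of vertices. For $i\in[2m]$, consider the $0$-chain
$$y_i=\sum_vA_{iv}u_v[v]=\sum_j a_{ij}x_j\bigl([i]+[j']\bigr).$$
Its coefficients sum to zero.

The augmented chains of the full simplex form an exterior algebra on which $\partial$ is a derivation. So for each $m$-subset $I\subset[2m]$,
$$y_I=\bigwedge_{i\in I}y_i=\sum_\sigma u_\sigma\det(A_{I,\sigma})\,\sigma$$
is a $k$-cycle of $K$ with coefficients in $R$. Applying a functional $\lambda\in R^*$ to the coefficients gives a $k$-cycle $\lambda y_I$ over $F$.

Write $\bar I=[2m]\setminus I$. Let $\mathcal I$ be the family of $m$-subsets of $[2m-1]$. It contains exactly one set from each pair $\{I,\bar I\}$. Define
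$$c(\lambda)=\sum_{I\in\mathcal I}(\lambda y_I)(\lambda y_{\bar I}),\qquad Q(\lambda)=\sum_{I\in\mathcal I}\nu(\lambda y_I,\lambda y_{\bar I}).$$

**Lemma 2.** *The polynomial $c(\lambda)$ is separated, and $Q(\lambda)\ne0$ whenever $\lambda\neq0$.*

*Proof.* Let $A_\sigma$ consist of the columns of $A$ indexed by $\sigma$. For $\lambda,\mu\in R^*$, Laplace expansion gives
$$\sum_{|I|=m}\lambda y_I\otimes\mu y_{\bar I}=\sum_{\sigma,\tau}\lambda(u_\sigma)\mu(u_\tau)\det(A_\sigma|A_\tau)\;\sigma\otimes\tau. \tag{5}$$
The determinant vanishes unless $\sigma$ and $\tau$ are disjoint.

*Separation.* For $\sigma\ne\tau$, the coefficient of $\sigma\tau$ in $c(\lambda)$ is the coefficient of $\sigma\otimes\tau$ in (5) with $\mu=\lambda$. The coefficient of $\sigma^2$ is $\lambda(u_\sigma)^2\det(A'_\sigma|A_\sigma)$, where $A'_\sigma$ is $A_\sigma$ with its last row replaced by zeros. This matrix has rank at most $m+1<2m$. So $c(\lambda)$ is separated.

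*Additivity.* The difference $Q(\lambda+\mu)-Q(\lambda)-Q(\mu)$ is the value of $\nu$ on the tensor (5). Only disjoint pairs occur in it. By (4) we may therefore replace $\nu(\sigma,\tau)$ by $\gamma\sigma\cdot\gamma'\tau$, where $\gamma'$ is a small generic translate of $\gamma$. The left side of (5) then gives a sum of intersection numbers of cycles in $\mathbb R^{2k}$, which is zero.

So $Q$ is additive. It is also homogeneous of degree two, and hence
$$Q(\lambda)=\sum_{|\alpha|=m}\lambda(x^\alpha)^2\,Q_\alpha \tag{6}$$
for some $Q_\alpha\in F$ independent of $\lambda$.

*The coefficients.* Take $\lambda$ to be evaluation at a point $x\in F^r$. Every $2m$-set of vertices has exactly one unordered alternating partition, so
$$\sum_\alpha x^{2\alpha}Q_\alpha=\sum_{|T|=2m}u_T\det A_T .$$
The right side is the sum of the coefficients of the chain
$$y_1\wedge\dots\wedge y_{2m}=\sum_{\phi\colon[2m]\to[r]}\Bigl(\prod_i a_{i\phi(i)}x_{\phi(i)}\Bigr)\bigwedge_i\bigl([i]+[\phi(i)']\bigr).$$
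In the last wedge each $[j']$ can be used at most once, so the wedge is a sum of $\prod_j(|\phi^{-1}(j)|+1)$ simplices. This number is odd exactly when all fibres of $\phi$ have even size. Since $F$ is infinite, we may compare coefficients of $x^{2\alpha}$ to get
$$Q_\alpha=\sum_{\phi\,:\ |\phi^{-1}(j)|=2\alpha_j\ \text{for all }j}\ \prod_i a_{i\phi(i)} .$$

Thus each $Q_\alpha$ is a nonempty sum of distinct squarefree monomials in the $a_{ij}$, and no monomial occurs for two different $\alpha$. Distinct squarefree monomials are linearly independent over the subfield of squares $\mathbb F_2(a_{ij}^2)$, as one sees by clearing denominators and comparing parities of exponents. By (6), $Q(\lambda)=0$ therefore forces $\lambda(x^\alpha)=0$ for all $\alpha$. ∎

### 4.3. Conclusion

Consider the linear map
$$R^*\to H_k(M;F)^{\mathcal I},\qquad\lambda\mapsto\bigl(f_*(\lambda y_I)\bigr)_{I\in\mathcal I}.$$
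If $\lambda$ is in its kernel, then Lemma 1 applied to $c(\lambda)$ gives $Q(\lambda)=0$, so $\lambda=0$ by Lemma 2. The map is injective, and hence
$$\binom{n-k-1}{k+1}=\dim R\le|\mathcal I|\,b=\binom{2k+1}{k+1}b .$$
This proves Theorem B. ∎

Since $\dim R\ge r=n-2k-1$, we get $n\le\binom{2k+1}{k}b+2k+1$, which again implies the main theorem of [G].
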